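# Integral models of spherical varieties and Luna's classification in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every complex spherical homogeneous space has a smooth model over $\mathbb Z[1/6]$ whose geometric fibres all have the same combinatorial invariants, and every wonderful variety has a wonderful model. The prime 3 needs to be inverted only in type $G_2$. The fibres are exactly the spherical homogeneous spaces without Frobenius twist, so Luna's classification holds verbatim for these spaces. All their embeddings are strongly $F$-regular, and their modules of sections have good filtrations.

## 1. Introduction

Let $G$ be a split connected reductive group over $\mathbb Z$, with Borel subgroup $B=TU$ and simple roots $S$. Let $k$ be algebraically closed of characteristic $p\ge 0$. A *spherical variety* is a normal $G_k$-variety with an open $B$-orbit. Its open $G$-orbit is $Y=G/H$ for a subgroup scheme $H$. The *datum* of $Y$ consists of:

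- the lattice $\Xi\subset X^*(T)$ of weights of rational $B$-eigenfunctions;
- the cone $\mathcal V\subset\operatorname{Hom}(\Xi,\mathbb Q)$ of $G$-invariant valuations;
- the set of *colours* ($B$-stable prime divisors) $D$, with their valuations $\rho_D\in\Xi^*$ and the numbers $n_{D,\alpha}$, $\alpha\in S$.

Here $n_{D,\alpha}=0$ if the minimal parabolic $P_\alpha$ stabilises $D$. Otherwise $\alpha$ *moves* $D$, and $n_{D,\alpha}$ is the degree of $P_\alpha\times^BD\to Y$. We call $Y$ and its embeddings **untwisted** if all these maps are separable. This is automatic for $p=0$. It also holds whenever the orbit map from $B$ to its open orbit is separable (§7.4).

### Previous results

Over $\mathbb C$, a spherical homogeneous space is determined by its datum (Losev [Lo]). The data that occur, called *Luna data*, are described by Luna's axioms (Luna [Lu], Bravi–Pezzini [BP], Cupit-Foutou [CF]). Embeddings of a given $Y$ are classified by coloured fans in every characteristic [Kn1].

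The classification of the spaces $Y$ for $p>0$ is open (see [Kn2, We]). Knop [Kn2] introduced the inseparable degrees above, and expressed the hope that the resulting data suffice for $p\ne2,3$. The known cases include symmetric spaces for $p\neq2$ [Sp], rank one [Kn3], and connected reductive $H$ (Knop–Röhrle [KR]).

Integral models with controlled fibres are known for groups and symmetric varieties [St, DS, BS], and reductive pairs have $\mathbb Z$-forms by inspection [KR]. Frobenius splitting and good filtrations are known for symmetric spaces and their parabolic inductions [Ta, BS]. For a general complex spherical variety, Frobenius splitting of its reduction was known for $p$ sufficiently large depending on the variety (Brion–Inamdar [BI]).

### New results

For the datum of an untwisted space, put

- $N=1$ if $G$ is simply laced and no $n_{D,\alpha}$ equals $2$;
- $N=6$ if $G$ has a factor of type $G_2$;
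- $N=2$ otherwise.

**Theorem A (classification).** Taking the datum is a bijection from isomorphism classes of untwisted spherical homogeneous $G_k$-spaces with $N\in k^\times$ onto Luna data with $N\in k^\times$.

For $p\geq5$, untwisted spherical varieties therefore have exactly the same classification as complex spherical varieties.

**Corollary.** Let $p\ge5$, or let $p=3$ and $G$ have no factor $G_2$. Conjugacy classes of smooth subgroups $H\subset G_k$ with $\mathfrak b+\operatorname{Ad}(g)\mathfrak h=\mathfrak g$ for some $g$ correspond bijectively to Luna data for which $X^*(T)/\Xi$ has no $p$-torsion.

**Theorem B (integral models).** Let $Y$ be any complex spherical homogeneous space, and put $R=\mathbb Z[1/N]$.

1. There is a flat closed subgroup scheme $\mathcal H\subset G_R$ such that $\mathcal Y=G_R/\mathcal H$ is smooth and quasi-projective, $\mathcal Y_{\mathbb C}\cong Y$, and every geometric fibre is untwisted with the datum of $Y$.
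2. If $Y$ has a wonderful compactification, then $\mathcal Y$ has a smooth projective equivariant compactification over $R$. Its boundary has relative normal crossings, and all its geometric fibres are wonderful.
3. Every affine embedding of $Y$ has a flat affine model over $R$ whose geometric fibres are the embeddings of the $\mathcal Y_k$ with the same coloured cone.

**Theorem C (geometry).** Let $X$ be an untwisted spherical variety in characteristic $p>0$, with $p\nmid N$. Then $H^0(X,\mathcal L)$ has a good filtration for every $G$-linearised line bundle $\mathcal L$. The local rings of $X$ are strongly $F$-regular, hence Cohen–Macaulay. If $X$ is projective, it is globally $F$-regular. In particular it is then Frobenius split, and nef line bundles have no higher cohomology.

We do not classify twisted spaces. Their data are not Luna data, and Theorem C fails for some of them [HL]. We use the existence theorem over $\mathbb C$ and do not reprove it.

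Theorem B(2) is false over $\mathbb Z$ in general. A model of $(\mathbb P^2,\text{conic})$ would specialise in characteristic 2 to a plane with a smooth conic. The common point of its tangent lines would be a fixed point off the boundary.

### Method

We start from Bravi and Cupit-Foutou [BCF], who relate wonderful varieties to the Alexeev–Brion deformations [AB] of a multicone over a flag variety (see also [Br, CF]). There are three main steps.

- A depth argument shows that the Cox ring of an untwisted variety is such a deformation (§4).
- The first-order deformations satisfy the same bounds in all our characteristics (§5). In characteristic zero such computations appear in [BCF, CF, BVS, ACF].
- We shrink the base of a characteristic-zero family until it is minimal at every prime (§6). This replaces obstruction theory.

## 2. Results that we use

For $J\subset S$, let $\Phi_J\subset\Phi$ be the root subsystem, $P_J\supset B$ the parabolic, $U_J$ its unipotent radical, and $P_J^-$ its opposite. Let $e_\beta,f_\beta$ be Chevalley root vectors. The divided powers $f_\alpha^{(m)}$, $\alpha\in S$, generate the distribution algebra of $U^-$. Simple roots are numbered as in Bourbaki. The *height* of a weight is its pairing with the sum of the positive coroots. *Spherical roots* are generators of the extremal rays of $-\mathcal V^\vee$.

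The following facts hold in every characteristic. Read $\Xi[1/p]$ as $\Xi$ when $p=0$.

**(K1)** [Kn2, §2]. One has $\alpha^\vee|_\Xi=\sum_Dn_{D,\alpha}\rho_D$. Each simple root has one of four types:

- (p): it moves no colour;
- (b): it moves one colour, with separable degree 1;
- (a): it moves two colours, each with separable degree 1;
- (2a): it moves one colour, with separable degree 2.

In type (a), $\alpha\in\Xi[1/p]$. In type (2a) with $p\neq2$, $\alpha\notin\Xi[1/p]$. Distinct roots moving the same colour are both of type (a) or both of type (b).

**(K2)** [Kn2, §5]. A simple root has type (a) or (2a) if and only if it is proportional to a spherical root. Two distinct roots of type (b) move the same colour if and only if they are orthogonal and form the support of a spherical root.

**(K3)** [Kn2, §6], [Kn1]. In a toroidal embedding, the spherical roots of an orbit are those vanishing on its cone. A spherical homogeneous space without spherical roots has a $U^-$-fixed point.

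**(G)** [Gr]. Let $O$ be a commutative $G_k$-algebra with $O^U$ finitely generated. Filter it by the largest submodules whose weights have height at most $j$. Then $O$ and $\operatorname{gr}O$ are finitely generated, and there is a finite equivariant inclusion $\operatorname{gr}O\subset\operatorname{ind}_{B^-}^GO^U$ which is an equality on $U$-invariants. It is an equality if and only if $O$ has a good filtration.

We also use the complex existence theorem.

**(L)** [Lu, BP, CF]. Let $\Xi\subset X^*(T)$ be a lattice, $\Sigma$ a linearly independent set of primitive elements of $\Xi$, $S^p\subset S$, and $\mathbf A$ a finite set with a map $\rho:\mathbf A\to\Xi^*$. Assume:

- (S) $S^p\perp\Xi$, and each pair $(\sigma,S^p)$ comes from a wonderful variety of rank one (listed in [Wa, Table 1]).
- (A) $\rho_D(\sigma)\le1$ for $D\in\mathbf A$ and $\sigma\in\Sigma$, with equality only if $\sigma\in S$. For each $\alpha\in\Sigma\cap S$, exactly two elements have $\rho_D(\alpha)=1$, and their sum is $\alpha^\vee|_\Xi$. These elements exhaust $\mathbf A$.
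- (Σ1) If $2\alpha\in\Sigma$ with $\alpha\in S$, then $\alpha^\vee$ is even on $\Xi$ and nonpositive on $\Sigma\setminus\{2\alpha\}$.
- (Σ2) If $\alpha\perp\alpha'$ are simple and $\alpha+\alpha'\in\Sigma\cup2\Sigma$, then $\alpha^\vee=\alpha'^\vee$ on $\Xi$.

Then some complex spherical homogeneous space has lattice $\Xi$, spherical roots $\Sigma$, roots $S^p$ of type (p), and colours $\mathbf A$ of type (a).

**Lemma 2.1.** If $\beta\in\Phi^+\setminus\Phi_J$ is not simple, then $\beta-\delta\in\Phi^+\setminus\Phi_J$ for some $\delta\in S$.

*Proof.* Write $\beta=\alpha+\eta$ with $\alpha$ simple and $\eta\in\Phi^+$. We are done unless $\eta\in\Phi_J$. In that case, over $\mathbb Q$, the vector $f_\eta$ is an iterated bracket of the $f_\delta$ with $\delta\in J$, and $[f_\eta,e_\beta]\ne0$. So $[f_\delta,e_\beta]\neq0$ for some $\delta\in J$. ∎

## 3. Multicones and their deformations

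A *colour monoid* is a monoid of dominant weights
$$\Gamma=\Gamma^\times\oplus\bigoplus_{D\in\Delta}\mathbb N\omega_D,$$
where $\Gamma^\times$ is a group and the numbers $n_{D,\alpha}=\langle\omega_D,\alpha^\vee\rangle$ satisfy $\sum_Dn_{D,\alpha}\le2$ for every $\alpha\in S$.

We fix such a monoid in §§3–6 and define $N$ as before. The ground ring $R$ is $\mathbb Z[1/N]$ or a field in which $N$ is invertible. Thus **all nonzero $n_{D,\alpha}$ and all nonzero constants in brackets $[e_\beta,e_{\beta'}]$ with $\beta+\beta'\in\Phi$ are units in $R$.**

Put $\Xi=\mathbb Z\Gamma$ and $T_\Xi=\operatorname{Hom}(\Xi,\mathbb G_m)$. Let $\rho_D\in\Xi^*$ be the coefficient of $\omega_D$, and put $\Delta(\alpha)=\{D:n_{D,\alpha}>0\}$. For $I\subset\Delta$ put
$$J_I=\{\alpha\in S:\Delta(\alpha)\subset I\},\qquad \Gamma_I=\{\lambda\in\Xi:\rho_D(\lambda)\ge0\text{ for }D\in I\}.$$
Write $S^p=J_\emptyset$, $P=P_{S^p}$, $P_u=U_{S^p}$ and $\Psi=\Phi^+\setminus\Phi_{S^p}$.

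Call $D$ *divisorial* if $J_{\{D\}}=S^p$. If $D$ is not divisorial, then $\rho_D$ is a positive multiple of $\alpha^\vee|_\Xi$ for each $\alpha\in J_{\{D\}}\setminus S^p$.

Let $\nabla(\lambda)=\operatorname{ind}_{B^-}^G\lambda\subset R[G]$. The multicone is
$$X_0=\operatorname{Spec}A_0,\qquad A_0=\bigoplus_{\lambda\in\Gamma}\nabla(\lambda),$$
with $\nabla(\lambda)$ in *degree* $\lambda$. Let $y_0\in X_0$ be evaluation at $1\in G$. Let $s^\lambda\in\nabla(\lambda)$ be the highest weight vector with $s^\lambda(y_0)=1$.

The algebra $A_0$ is $R$-free, compatible with base change, and generated by the pieces whose degrees generate $\Gamma$ [J, II.4.5, II.14.20]. Over a field it is a normal domain. For $p>0$ the ring $k[G/U^-]$ is strongly $F$-regular [Ha]. Hence so is the direct summand $A_0$ of $k[G/U^-]\otimes k[\Gamma]$, and $A_0$ is Cohen–Macaulay.

Put $s_I=\prod_{D\notin I}s^{\omega_D}$. This section defines the big cell of $G/P_{J_I}^-$, so
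$$A_0[s_I^{-1}]=R[U_{J_I}]\otimes\bigoplus_{\lambda\in\Gamma_I}H^0(P_{J_I}^-/P^-,\mathcal L_\lambda).\tag{1}$$
If $J_I=S^p$, this is a polynomial ring $R[\Gamma_I][x_\beta:\beta\in\Psi]$, where $x_\beta$ has degree $0$ and weight $-\beta$.

A *base* is a commutative $\mathbb NS$-graded $R$-algebra $C$ with $C_0=R$ and with each $C_\gamma$ finitely generated over $R$. Let $C_+$ be its augmentation ideal. A *deformation* over $C$ is a commutative $X^*(T)$-graded $C$-algebra $A$, free as a graded $C$-module, with a $C$-linear graded $G$-action and an equivariant graded isomorphism $A/C_+A\cong A_0$. It is *trivial* if it is isomorphic to $C\otimes A_0$ as a deformation.

By the graded Nakayama lemma, any homogeneous lifts of a basis of $A_0$ form a $C$-basis of $A$. Each $s^\lambda$ has a unique lift of degree and weight $\lambda$, again written $s^\lambda$. These lifts are $U$-invariant and multiplicative.

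The fibre $A(c)$ at a $k$-point $c$ of $\operatorname{Spec}C$ is filtered by heights of degrees, with associated graded $A_0$. It is therefore a finitely generated normal domain with $A(c)^U=k[\Gamma]$.

**Lemma 3.1.** If $J_I=S^p$, then $A[s_I^{-1}]=C[\Gamma_I][x_\beta]$ for any lifts $x_\beta$ of degree $0$ and weight $-\beta$. The action map
$$P_u\times\{x_\beta=0\text{ for all }\beta\}\longrightarrow\operatorname{Spec}A[s_I^{-1}]$$
is an isomorphism.

*Proof.* Grade all the rings by degree minus weight, which lies in $\mathbb NS$. Both assertions concern graded maps of flat $C$-modules that are isomorphisms modulo $C_+$, by (1). Apply Nakayama's lemma to the cokernel and then to the kernel. ∎

## 4. Normality forces a good filtration

**Proposition 4.1.** Let $O$ be a normal $G_k$-domain with $O^U\cong k[\Gamma]$. Then $\operatorname{gr}O=A_0$ and $O$ has a good filtration. Moreover, $O$ is the fibre at $1$ of a deformation over $k[\mathbb NS]$.

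*Proof.* The first assertion is clear for $p=0$, so let $p>0$. By (G), $\operatorname{gr}O\subset A_0$ is a finite extension, and $\operatorname{gr}O$ contains the simple modules $L(\lambda)$ generated by the $s^\lambda$. Let $Z\subset\operatorname{Spec}\operatorname{gr}O$ be the support of $A_0/\operatorname{gr}O$.

*Step 1: $Z$ has codimension at least 3.* Suppose $\dim P_{J_I}/P\le1$. We show that $(\operatorname{gr}O)[s_I^{-1}]$ contains both factors of (1).

The map
$$G/P_{J_I}^-\longrightarrow\prod_{D\notin I}\mathbb P(L(\omega_D)^*)$$
is injective on points. The kernel of its differential at the base point is $B^-$-stable. If it were nonzero, Lemma 2.1 would put some $e_\alpha$ with $\alpha\in S\setminus J_I$ in it. But the derivative of $f_\alpha s^{\omega_D}/s^{\omega_D}$ along $e_\alpha$ is $\pm n_{D,\alpha}$, which is nonzero for some $D\notin I$. So the map is a closed immersion, and the functions $L(\omega_D)/s^{\omega_D}$ generate the first factor.

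The variety $P_{J_I}^-/P^-$ is a point or the projective line of a simple root $\alpha$. The second factor is thus generated by the $s^\lambda$, $\lambda\in\Gamma_I$, and, in the latter case, the $f_\alpha^js^{\omega_D}$ with $j\le n_{D,\alpha}$. All of these lie in $(\operatorname{gr}O)[s_I^{-1}]$.

The $G$-orbits of the multicone are indexed by the sets $I=\{D:\nabla(\omega_D)\text{ vanishes on the orbit}\}$. The orbit indexed by $I$ meets $\{s_I\neq0\}$ and has codimension $|I|+\dim P_{J_I}/P$. Since $Z$ is $G$-stable, only orbits with $\dim P_{J_I}/P\ge2$ can map into it. These have codimension at least 3.

*Step 2: $Z$ is empty.* We use a standard Lefschetz-type argument. As $A_0$ is Cohen–Macaulay,
$$H^1_Z(\operatorname{gr}O)=A_0/\operatorname{gr}O,\qquad H^2_Z(\operatorname{gr}O)=0.$$
Let $\widehat O$ be the Rees algebra, so that $\widehat O/t=\operatorname{gr}O$ and $\widehat O[t^{-1}]=O[t^{\pm1}]$. It is finitely generated. It is normal, because $t$ is prime and $\widehat O[t^{-1}]$ is normal. The set $Z$ has codimension at least 4 in its spectrum. Hence every point $x\notin Z$ satisfies
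$$\operatorname{depth}\widehat O_x+\operatorname{codim}(Z\cap\bar x,\bar x)\ge3.$$
Under this condition, Grothendieck's finiteness theorem [SGA2, VIII.2.3] says that $H^2_Z(\widehat O)$ is finitely generated. It is therefore killed by a power of $t$. Normality gives $H^1_Z(\widehat O)=0$, so we have an exact sequence
$$0\to H^1_Z(\operatorname{gr}O)\to H^2_Z(\widehat O)\xrightarrow{\,t\,}H^2_Z(\widehat O)\to0.$$
All its terms must vanish. Thus $\operatorname{gr}O=A_0$, and (G) gives a good filtration.

*Step 3.* Let $O_{\le\mu}$ be the largest submodule of $O$ whose weights are all $\le\mu$. By truncation of good filtrations [J, II.4.20 and Chapter A], it has a good filtration with factors $\nabla(\lambda)$ for $\lambda\in\Gamma$, $\lambda\le\mu$. Lift a basis of each $\nabla(\lambda)$ to $O_{\le\lambda}$. These lifts form a $k[\mathbb NS]$-basis of $\bigoplus_\mu O_{\le\mu}$, which is the required deformation. ∎

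## 5. First-order deformations

### 5.1. Admissible weights

Call $\sigma\in\Xi$ *admissible* if it is of one of the following four kinds. In (ii)–(iv) we also require $\rho_D(\sigma)\le0$ for every divisorial $D$.

(i) $\sigma=\alpha\in S$. The set $\Delta(\alpha)$ consists of two divisorial elements, both with $\rho_D(\alpha)=1$, and $\rho_D(\alpha)\le0$ for all other $D$.

(ii) $\sigma=2\alpha$ with $\alpha\in S$, and $n_{D,\alpha}=2$ for some $D$.

(iii) $\sigma=\alpha+\alpha'$, where $\alpha\perp\alpha'$ are simple and $\alpha^\vee=\alpha'^\vee$ on $\Xi$.

(iv) $\sigma$ and $E_\sigma=\operatorname{supp}\sigma\setminus S^p$ appear in this table.

| Support | $\sigma$ | Indices of $E_\sigma$ |
|---|---|---|
| $A_n$, $n\ge2$ | $\alpha_1+\dots+\alpha_n$ | $\{1,n\}$ |
| $B_n$, $n\ge2$ | $\alpha_1+\dots+\alpha_n$ | $\{1,n\}$ |
| $C_n$, $n\ge3$ | $\alpha_1+2\alpha_2+\dots+2\alpha_{n-1}+\alpha_n$ | $\{2\}$ or $\{1,2\}$ |
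| $F_4$ | $\alpha_1+2\alpha_2+3\alpha_3+2\alpha_4$ | $\{4\}$ |
| $G_2$ | $\alpha_1+\alpha_2$ | $\{1,2\}$ |
| $B_n$, $n\ge2$ | $2\alpha_1+\dots+2\alpha_n$ | $\{1\}$ |
| $B_3$ | $\alpha_1+2\alpha_2+3\alpha_3$ | $\{3\}$ |
| $D_n$, $n\ge3$ | $2\alpha_1+\dots+2\alpha_{n-2}+\alpha_{n-1}+\alpha_n$ | $\{1\}$ |
| $G_2$ | $4\alpha_1+2\alpha_2$ | $\{1\}$ |

In the first five rows $\sigma$ is a root, and its largest pairing with a simple coroot is 1. In the last four it pairs to 2 with the coroot of the single element of $E_\sigma$, and that element is adjacent to $S^p$. Admissibility does not depend on the characteristic.

**Lemma 5.1.** Distinct admissible weights satisfy $(\sigma,\tau)\le0$. Hence the set of all admissible weights is linearly independent.

*Proof.* Suppose $(\sigma,\tau)>0$. We eliminate the four kinds in turn.

If $\sigma=\alpha$, then $\rho_D(\tau)>0$ for a divisorial $D\in\Delta(\alpha)$. So $\tau$ is simple too, which is impossible.

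If $\sigma=2\alpha$, then $\alpha\perp S^p$ and $\langle\tau,\alpha^\vee\rangle$ is positive and even. This forces $\tau=\alpha+\alpha'$ of kind (iii). But $\alpha^\vee$ and $\alpha'^\vee$ differ on $\sigma$.

If $\sigma=\alpha+\alpha'$ is of kind (iii), then $\tau$ pairs positively with both roots. So $\tau$ is in the first row, with $n\ge3$ and ends $\alpha,\alpha'$. Then $\sigma$ is not orthogonal to $\alpha_2\in S^p$, which is impossible.

Finally let both weights be in the table. Since $\sigma\perp S^p$, its support is a connected component of $S^p\cup E_\sigma$, and likewise for $\tau$. The sets $E_\sigma$ and $E_\tau$ meet. They are nested: this is clear if one is a singleton, and otherwise $\sigma$, $\tau$ and $\sigma-\tau$ are roots. By the table, $E_\sigma=E_\tau$ would give $\sigma=\tau$.

So we may assume $E_\tau=\{\alpha\}$ and $E_\sigma=\{\alpha,\alpha'\}$, with $(\sigma,\alpha)>0$. The support of $\tau$ is the component of $\alpha$ in $\operatorname{supp}\sigma\setminus\{\alpha'\}$. It has type $A_m$ or $C_m$ with first vertex $\alpha$. The table has no such entry.

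Independence follows because the weights lie in an open half-space. ∎

### 5.2. The class of a deformation

On any deformation let $B^-$ act by $b\star f=\mu(b)^{-1}bf$ for $f\in A_\mu$. This action fixes $y_0$, so $B^-$ acts on $V=T_{y_0}X_0$.

Put $\mathfrak a=\operatorname{Hom}(\Xi,R)$. By (1), $V$ is the quotient of $\mathfrak g\oplus\mathfrak a$ that identifies $x\in\mathfrak p^-$ with the functional $\lambda\mapsto d\lambda(x)$. The action is adjoint on $\mathfrak g$ and trivial on $\mathfrak a$. Thus
$$V=\mathfrak a\oplus\bigoplus_{\beta\in\Psi}Re_\beta,\qquad f_\alpha e_\alpha=-h_\alpha,\qquad h_\alpha=\sum_Dn_{D,\alpha}\rho_D\in\mathfrak a .$$

Now let $R=\kappa$ be a field. Let $K_I\subset V$ be spanned by the $\rho_D$ with $D\in I$ and the $e_\beta$ with $\beta\in\Psi\cap\Phi_{J_I}$. The $\rho_D$ are linearly independent in $\mathfrak a$, so for simple $\alpha$ we have $h_\alpha\in K_I$ exactly when $\alpha\in J_I$. Consequently $V/K_I$ has the same description as $V$, with $P_{J_I}^-$ in place of $P^-$. With Lemma 2.1 this gives:

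$(*)$ *$V/K_I$ is a $P_{J_I}^-$-module, and its $\mathfrak u^-$-invariants have weight zero.*

A *first-order deformation of degree $\gamma\in\mathbb NS\setminus\{0\}$* is a deformation $A$ over $\kappa[\epsilon]/(\epsilon^2)$ with $\deg\epsilon=\gamma$. By Lemma 3.1, the tangent space $\widetilde V$ of $\operatorname{Spec}A$ at $y_0$ is an extension
$$0\to V\to\widetilde V\to\kappa_\gamma\to0.$$
Let $[A]\in\operatorname{Ext}^1_{B^-}(\gamma,V)$ be its class. The same definition works over $\mathbb Z[1/N]$.

**Proposition 5.2.** A first-order deformation is trivial if and only if its class is zero. The classes in degree $\gamma$ span a space of dimension at most one, which is zero unless $\gamma$ is admissible.

*Proof.* If $\gamma\notin\Xi$, the subalgebra $\bigoplus_{\mu\in\Xi}A_\mu$ trivialises $A$. So assume $\gamma\in\Xi$.

Choose $w\in\widetilde V$ of weight $\gamma$ with $w(\epsilon)=1$. It is unique, except that a multiple of $e_\gamma$ may be added when $\gamma$ is a root. The vectors $f_\alpha^{(m)}w\in V$, for $\alpha\in S$ and $m\ge1$, determine the class. The class vanishes exactly when some choice of $w$ is $U^-$-invariant.

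*Step 1: divisorial $D$.* Let $D$ be divisorial with $\rho_D(\gamma)>0$. Take $w_D=\partial/\partial\epsilon$ in the coordinates of Lemma 3.1 for $I=\{D\}$. It kills $A_\mu$ whenever $\rho_D(\mu)<\rho_D(\gamma)$.

This vanishing condition is $B^-$-stable. A vector of $V$ satisfying it kills all $x_\beta$ and all $s^\lambda$ with $\rho_D(\lambda)=0$. If $\rho_D(\gamma)\geq2$, it also kills $s^{\omega_D}$. Therefore
$$f_\alpha^{(m)}w_D\in\kappa\rho_D,\qquad\text{and}\qquad f_\alpha^{(m)}w_D=0\ \text{ if }\rho_D(\gamma)\ge2.\tag{2}$$

*Step 2: class zero implies trivial.* Let $w$ be $U^-$-invariant. For $D$ as in Step 1, the vector $w-w_D\in V$ has weight $\gamma$ and is invariant modulo $K_{\{D\}}=\kappa\rho_D$. By $(*)$, $w=w_D$.

Define an equivariant algebra map $\phi:A\to\kappa[G][\epsilon]$ by
$$\phi(f)(g)=(g^{-1}f)(y_0)+\epsilon\,w(g^{-1}f).$$
It maps $A_\mu$ into $\nabla(\mu)\oplus\epsilon\nabla(\mu-\gamma)$.

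Suppose $A_\mu\ne0$ and $\mu-\gamma\notin\Gamma$. Then $0\le\rho_D(\mu)<\rho_D(\gamma)$ for some $D$. If $D$ is divisorial, $w$ kills $A_\mu$. If not, $\mu-\gamma$ is not dominant. In both cases the second component vanishes. So $\phi$ maps into $A_0[\epsilon]$. It is the identity modulo $\epsilon$, hence an isomorphism.

From now on suppose $[A]\ne0$.

*Step 3: $\gamma=m\alpha$ with $\alpha\in S$.* Only $f_\alpha^{(m)}w\in\mathfrak a$ and, for $m\geq2$, $f_\alpha^{(m-1)}w\in\kappa e_\alpha$ can be nonzero. The first determines the second, since $f_\alpha f_\alpha^{(m-1)}=mf_\alpha^{(m)}$ and $h_\alpha\ne0$.

We have $f_\alpha^{(m)}s^\lambda=0$ when $\langle\lambda,\alpha^\vee\rangle<m$. Evaluating on generators of $\Gamma$ gives
$$f_\alpha^{(m)}w\in\operatorname{span}\{\rho_D:n_{D,\alpha}\ge m\}.$$
So $m\le2$. If $m=2$, then some $n_{D,\alpha}=2$, the classes lie on a line, and $f_\alpha w\neq0$. By (2), $\gamma$ is admissible of kind (ii).

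If $m=1$, the class lies in $\operatorname{span}\{\rho_D:D\in\Delta(\alpha)\}/\kappa h_\alpha$. So $|\Delta(\alpha)|=2$ and this space is a line. Any $D$ with $\rho_D(\alpha)>0$ is divisorial, since otherwise $\rho_D$ is a positive multiple of a different simple coroot. By (2), such a $D$ has $\rho_D(\alpha)=1$, and a multiple of $\rho_D$ represents the class. Thus $D\in\Delta(\alpha)$. As $\langle\alpha,\alpha^\vee\rangle=2$, we obtain kind (i).

*Step 4: reduction of the remaining case.* Let $\gamma$ not be a multiple of a simple root. Comparing weights in (2) shows that $\rho_D(\gamma)\le0$ for all divisorial $D$.

In any extension of $\kappa_\gamma$ by $V$, suppose that $f_\alpha w=0$ for all simple $\alpha$. By $(*)$, the $B^-$-module $\widetilde V^{\mathfrak u^-}$ is $\mathfrak a\oplus\kappa w$. Comparing weights gives $f_\alpha^{(m)}w=0$ for all $m\geq1$, so the extension splits. Hence, with
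$$\Pi=\{\alpha\in S:\gamma-\alpha\in\Psi\},$$
we have
$$\dim\operatorname{Ext}^1_{B^-}(\gamma,V)\le\begin{cases}|\Pi|-1&\text{if }\gamma\in\Phi,\\ |\Pi|&\text{otherwise.}\end{cases}\tag{3}$$

Some simple coroot is positive on $\gamma$, so we can choose $D$ with $\rho_D(\gamma)>0$. It is not divisorial. Put $J=J_{\{D\}}$. Then $J\setminus S^p$ is nonempty, and all its elements pair positively with $\gamma$. We claim that
$$\gamma-\alpha'\in\Phi_J\quad\text{for some }\alpha'\in\Pi.\tag{4}$$

This is clear if $\gamma\in\mathbb ZJ$. Otherwise put $Q=P_J^-$ and $M=V/K_{\{D\}}$. Since $\operatorname{ind}_{B^-}^Q(-\gamma)=0$, the induction spectral sequence [J, I.4.5] gives
$$\operatorname{Ext}^1_{B^-}(\gamma,M)\hookrightarrow\big(M\otimes R^1\operatorname{ind}_{B^-}^Q(-\gamma)\big)^Q.$$
The unipotent radical $Q_u$ acts trivially on the second factor, whose weights lie in $-\gamma+\mathbb ZJ$. A nonzero invariant would therefore give a nonzero Levi submodule of $M^{Q_u}$ with weights in $\gamma+\mathbb ZJ$. That submodule would contain a $U^-$-invariant vector, contradicting $(*)$.

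So $w$ can be chosen with all $f_\alpha w\in K_{\{D\}}$. One of these vectors is nonzero, which proves (4).

*Step 5: disconnected support.* Choose $\alpha$ with $f_\alpha w\neq0$, and put $\beta=\gamma-\alpha$. Then $\alpha$ is orthogonal to the support of $\beta$.

If $\beta$ is not simple, take $\delta\in S$ with $\beta-\delta\in\Psi$. Then $f_\delta f_\alpha w\ne0$. But $f_\delta w=0$, and $f_\delta$ commutes with $f_\alpha$, a contradiction.

So $\beta$ is simple. Write $f_\alpha w=ce_\beta$ and $f_\beta w=c'e_\alpha$. Commutation gives $ch_\beta=c'h_\alpha$. Hence the classes lie on a line and $\Delta(\alpha)=\Delta(\beta)$. One of the two roots lies in $J\setminus S^p$, so both sets are $\{D\}$. The two coroots are thus proportional on $\Xi$, and both take the value 2 on $\gamma$. This is kind (iii).

*Step 6: connected support.* By (4), each root in the support of $\gamma$ satisfies one of the following:

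$(\dagger)$ it lies in $S^p$; or it pairs positively with $\gamma$; or it lies in $\Pi$ and has coefficient 1 in $\gamma$.

In the third case $\langle\gamma,\alpha^\vee\rangle=2+\langle\gamma-\alpha,\alpha^\vee\rangle$. This is nonnegative unless $\gamma=\alpha_1+\alpha_2$ in $G_2$. That weight is in the table, and (3) gives the dimension bound. In all other cases $\gamma$ is dominant for the root system of its support, in which we now work.

Suppose $\gamma$ is a root. It is then the highest root $\theta$ or the highest short root $\theta_s$, and $|\Pi|\ge2$ by (3). This leaves $\theta$ in $A_n$, and $\theta_s$ in $B_n$, $C_n$ and $F_4$. The indices of $\Pi$ are respectively
$$\{1,n\},\quad\{1,n\},\quad\{1,2\},\quad\{3,4\}.$$
Now (3) gives the bound and $(\dagger)$ gives $E_\gamma$. In type $B_n$, note that $\alpha_1\in\Pi$ forces $\alpha_n\notin S^p$.

Suppose $\gamma$ is not a root. For $\alpha\in\Pi$, the root $\beta=\gamma-\alpha$ has $(\beta,\alpha)\ge0$. For every other simple root $\delta$ it satisfies
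$$\langle\beta,\delta^\vee\rangle\ge-\langle\alpha,\delta^\vee\rangle\geq0.$$
So $\beta$ is $\theta$ or $\theta_s$, and it is positive on every neighbour of $\alpha$. Reading these inequalities off the Dynkin diagrams, and discarding the cases where $\alpha+\beta$ is a root, leaves $\beta=\theta$ and
$$(\Phi,\alpha)=(B_n,\alpha_1),\ (B_3,\alpha_3),\ (D_n,\alpha_1),\ (G_2,\alpha_1),\ (A_2,\alpha_1),$$
up to diagram automorphisms. Here $D_3=A_3$ is included.

In each case $\gamma$ is orthogonal to the other simple roots. Every element of $\Pi$ pairs positively with $\gamma$, so $\Pi=\{\alpha\}$. By $(\dagger)$, $E_\gamma=\{\alpha\}$. The first four cases are the last four rows of the table.

In the last case, $\gamma=2\alpha_1+\alpha_2$ and $\alpha_2\in S^p$. Thus $f_2w=f_1^{(2)}w=0$. The Serre relation
$$f_1f_2f_1=f_1^{(2)}f_2+f_2f_1^{(2)}$$
gives $f_1f_2f_1w=0$. But this vector is a nonzero multiple of $h_{\alpha_1}\neq0$. So the last case does not occur. ∎

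## 6. Minimal deformations

Let $A$ be a deformation over $C$, and put $\bar C=C_+/C_+^2$. Let $\kappa$ be the residue field of a maximal ideal of $R$. A nonzero $R$-linear map $\ell:\bar C_\gamma\to\kappa$ defines a surjection $C\to\kappa[\epsilon]$, hence a first-order deformation $A_\ell$. Call $A$ *minimal* if no $A_\ell$ is trivial.

We say that $A$ *descends* to a graded subalgebra $C'$ if it is the base change of a deformation over $C'$. The next lemma is a variant of Schlessinger's fibre-product construction.

**Lemma 6.1.** If $A_\ell$ is trivial, then $A$ descends to the subalgebra $C'$ obtained by replacing $C_\gamma$ with the kernel of $\ell$.

*Proof.* Let $A'$ be the preimage of $A_{0,\kappa}$ under $A\to A_\ell\cong A_{0,\kappa}[\epsilon]$. It is a graded $G$-stable subalgebra. Lift a basis of $A_0$ to $A$, and correct the lifts by elements of $C_\gamma A$ so that they lie in $A'$. They then form both a $C$-basis of $A$ and a $C'$-basis of $A'$. ∎

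Apply the lemma repeatedly, treating the degrees in order of increasing height. A step in degree $\gamma$ changes $C$ only in degree $\gamma$, and $A$ only in degrees $\gamma+\Gamma$. It does not affect the $A_\ell$ in degrees treated earlier. So, **if finitely many steps suffice in each degree**, the process stabilises degree by degree, and the intersection is a minimal deformation to which $A$ descends.

Over a field this finiteness is automatic. Also $[A_\ell]$ is linear in $\ell$, since it is pulled back from the extension
$$0\to V\to T_{y_0}\operatorname{Spec}A\to\bar C^*\to0.$$
Proposition 5.2 and Lemma 5.1 therefore give:

**Corollary 6.2.** Over a field, every deformation descends to a minimal one. The base of a minimal deformation is generated by elements $t_\sigma$ of distinct admissible degrees $\sigma$. If the base is a domain, it is the polynomial ring in these elements. Minimality is preserved by field extension.

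### 6.1. The valuation cone

Let $A$ be a deformation over $R[t_\sigma:\sigma\in\Sigma]$, where $\Sigma$ is a set of admissible weights. Let $M_D$ be the $G$-module generated by $s^{\omega_D}$. Let $\mathcal U\subset\operatorname{Spec}A$ be the open set where no $M_D$ vanishes. Equivalently, $\mathcal U=G\cdot\{s_\emptyset\neq0\}$.

On each chart $\{\prod_Dm_D\neq0\}$ with $m_D\in M_D$, there are units of every degree in $\Xi$. So $\mathcal U$ is a torsor under the grading torus $T_\Xi$ over a scheme
$$\mathcal W=\mathcal U/T_\Xi.$$
This scheme is affine over $\prod_D\mathbb P(M_D^*)$, hence quasi-projective.

By Lemma 3.1, $\mathcal W$ is the $G$-saturation of an open subset $P_u\times\mathbb A^\Sigma$. The coordinates $t_\sigma/s^\sigma$ have weights $-\sigma$. Thus $\mathcal W$ is smooth, and the $G$-stable divisors $\{t_\sigma=0\}$ have relative normal crossings. In each geometric fibre their strata are the orbits. That fibre is a simple toroidal embedding with lattice $\mathbb Z\Sigma$ and cone $\{v:v(\Sigma)\le0\}$.

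**Proposition 6.3.** If $R=k$ and $A$ is minimal, then the valuation cone of $\operatorname{Spec}A(1)$ is $\{v:v(\sigma)\le0\text{ for all }\sigma\in\Sigma\}$.

*Proof.* Let $v(\Sigma)\le0$. Filter $A(1)$ by the sums of the images of the $A_\mu$ with $v(\mu)\ge c$, for $c\in\mathbb Q$. The associated graded algebra is the fibre at the point with $t_\sigma=1$ if $v(\sigma)=0$ and $t_\sigma=0$ otherwise. It is a domain. So the filtration defines an invariant valuation inducing $v$, with value group $v(\Xi)$.

For the converse, we show that the only $U^-$-fixed point of $\mathcal W$ is the image of $y_0$. By minimality, Proposition 5.2 and $(*)$, all $U^-$-invariants in $T_{y_0}\operatorname{Spec}A$ have weight zero. The subscheme
$$\{s^\lambda=1\text{ for all }\lambda\in\Gamma\}\cong P_u\times\mathbb A^\Sigma$$
is contracted to $y_0$ by the $\star$-action of $T$, and its tangent weights are nonzero. Its intersection with the $U^-$-fixed locus is $T$-stable and has zero tangent space at $y_0$. So this intersection is $\{y_0\}$.

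A $U^-$-fixed point of $\mathcal W$ lifts to a fixed point $y\in\mathcal U$, since $U^-$ has no characters. Then $By$ is dense in $Gy$, so $s_\emptyset(y)\ne0$. Hence $y\in T_\Xi\, y_0$, as claimed.

If the cone of $\mathcal W$ were smaller than its valuation cone, one of its facets would meet the interior of the valuation cone. By (K3), the corresponding rank-one orbit would contain a $U^-$-fixed point. We have just excluded this. Since the open orbit of $\operatorname{Spec}A(1)$ dominates $\mathcal W$, all its invariant valuations satisfy $v(\Sigma)\le0$. ∎

### 6.2. Uniqueness and integrality

**Theorem 6.4.** Let $\Gamma$ be a colour monoid.

(a) Over $k$, every affine spherical variety with weight monoid $\Gamma$ is $\operatorname{Spec}A(1)$ for a minimal deformation $A$ over $k[t_\sigma:\sigma\in\Sigma]$, where $\Sigma$ consists of admissible weights. The variety is determined by $\Gamma$ and its valuation cone.

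(b) If $\Sigma$ occurs over $\mathbb C$, there is a deformation over $\mathbb Z[1/N][t_\sigma:\sigma\in\Sigma]$ whose base change to every field is minimal.

*Proof of (a).* The first assertion follows from Proposition 4.1 and Corollary 6.2. By Proposition 6.3 and Lemma 5.1, the valuation cone determines $\Sigma$.

Let $A,A'$ be minimal over the same ring $C=k[t_\sigma]$. The fibre product $A\times_{A_0}A'$ is a deformation over $C\times_kC$. Descend it to a minimal one, whose base has generators $u_\tau$ of distinct admissible degrees.

By Lemma 5.1, both projections to $C$ kill $u_\tau$ for $\tau\notin\Sigma$. By minimality of $A$ and $A'$, each $u_\sigma$ with $\sigma\in\Sigma$ occurs, and both projections send it to a nonzero multiple of $t_\sigma$. Thus $A(1)$ and $A'(1)$ are fibres of one deformation at two points conjugate under the grading torus. They are therefore $G$-isomorphic.

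*Proof of (b).* We first note a spreading-out property. Let $K$ be a field of characteristic zero, and let $R\subset K$ be $\mathbb Q$ or $\mathbb Z[1/N]$. Then any deformation $A$ over a $K$-base $C$ comes from a deformation over a finitely generated $R$-base $C'\subset C$.

Indeed, present $A_{0,R}$ as $\operatorname{Sym}(M)/(r_1,\dots,r_m)$, where $M$ is a finite sum of modules $\nabla_R(\lambda)$ and the $r_j$ are homogeneous. By complete reducibility, $M$ lifts equivariantly to $A$, preserving degrees. Each $r_j$ becomes a combination of monomials in $M$ with homogeneous coefficients in $C_+$. Let $C'$ be generated over $R$ by these coefficients, and let $A'$ be generated over $C'$ by $M$. Then $A_{0,R}$ surjects onto $A'/C'_+A'$. So lifts of a basis of $A_{0,R}$ span $A'$ over $C'$. They are independent because they form a $C$-basis of $A$.

Apply this to the complex deformation with $R=\mathbb Q$, and then apply Corollary 6.2. We get a minimal deformation over a polynomial $\mathbb Q$-subalgebra of $\mathbb C[t_\sigma]$. The degrees of its generators are admissible and lie in $\mathbb N\Sigma$, so they lie in $\Sigma$. All of $\Sigma$ occurs, because the complex deformation is minimal.

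Spread out again with $R=\mathbb Z[1/N]$, and rescale the variables. We get a deformation over $R[t_\sigma]$ which is minimal over $\mathbb Q$. Now run the shrinking process of Lemma 6.1. At every stage the base $C'$ satisfies $C'\otimes\mathbb Q=\mathbb Q[t_\sigma]$. We check that the process terminates in each degree $\gamma$.

- If $\gamma\notin\Sigma$, then $\bar C'_\gamma$ is a finite group, and each step decreases its order.
- If $\gamma=\sigma\in\Sigma$, then $C'_\sigma=R\,mt_\sigma$, and each step multiplies $m$ by a prime not dividing $N$. Sending $mt_\sigma$ to $\epsilon$ defines a class $c_m\in H^1(U_R^-,V_R)_\sigma$, and $c_1=mc_m$. This $R$-module is finitely generated, because the weight spaces of the Hochschild complex are. The class $c_1$ is not torsion, by minimality over $\mathbb Q$. So $m$ is bounded.

We obtain a minimal deformation over some $C''\subset R[t_\sigma]$. If $\bar C''_\gamma\neq0$, it has a quotient $\mathbb F_p$ with $p\nmid N$, so $\gamma$ is admissible by Proposition 5.2. Since $\gamma\in\mathbb N\Sigma$, Lemma 5.1 gives $\gamma\in\Sigma$. Hence $C''=R[m_\sigma t_\sigma]$ is a polynomial ring. The deformation is minimal over $\mathbb Q$ and over every $\mathbb F_p$ with $p\nmid N$. ∎

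## 7. Proofs of the main theorems

Replace $G$ by a finite central cover that is the product of a simply connected group and a torus. This does not change the data. The kernel will act trivially on our flat models, because it does so on their complex fibres.

### 7.1. The Cox construction

Let $X$ be an untwisted spherical variety, and let $\Delta$ be the set of all its $B$-stable prime divisors. Linearise each $\mathcal O(D)$ on the smooth locus $X_{\rm reg}$ so that the torus factor of $G$ fixes the canonical section. Let $\widetilde X\to X_{\rm reg}$ be the associated torsor under $T_\Delta=\mathbb G_m^\Delta$, and put
$$O(X)=H^0(\widetilde X,\mathcal O)=\bigoplus_{m\in\mathbb Z^\Delta}H^0\Big(X,\mathcal O\big(\textstyle\sum m_DD\big)\Big).$$

The variety $\widetilde X$ is spherical under $G\times T_\Delta$. Its Borel-stable prime divisors are the preimages of the $D$, with the same numbers $n_{D,\alpha}$. Each is cut out by its canonical section, of some weight $\omega_D$. These divisors generate the class group, so $O(X)$ is factorial.

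By (K1), $\langle\omega_D,\alpha^\vee\rangle=n_{D,\alpha}$. The lattice of $\widetilde X$ is $\widetilde\Xi=\Xi\oplus\bigoplus_D\mathbb Z\omega_D$, and $\rho_D$ extends to it by $\rho_D(\omega_{D'})=\delta_{DD'}$. The valuation cone is the preimage of $\mathcal V$ [Kn2, §3]. The weight monoid of $O(X)$ is
$$\Gamma=\{\lambda\in\widetilde\Xi:\rho_D(\lambda)\ge0\text{ for all }D\}.$$
It is a colour monoid because $X$ is untwisted.

If $X=Y$ is homogeneous, this monoid and cone depend only on the datum of $Y$. Moreover, $\widetilde Y$ is quasi-projective with trivial Picard group, hence quasi-affine. So it is the open orbit of $\operatorname{Spec}O(Y)$.

### 7.2. Uniqueness and Luna's axioms

By Theorem 6.4(a), the datum of an untwisted $Y$ determines $O(Y)$. It therefore determines $\widetilde Y$ and $Y=\widetilde Y/T_\Delta$. This is the injectivity in Theorem A.

The same theorem shows that the spherical roots of $Y$ are proportional to a set $\Sigma$ of admissible weights. These lie in $\widetilde\Xi\cap\mathbb ZS\subset\Xi$, and they are linearly independent.

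The primitive element of $\Xi$ on the ray of $\sigma$ is $\sigma$ or $\sigma/2$. The latter is possible only for kind (iii) and the last four rows of the table, since (K1) excludes it for $2\alpha$. All these weights and halves occur in the rank-one list with the indicated $S^p$. This gives (S).

By (K2), the roots of type (a) are $\Sigma\cap S$, and those of type (2a) are $\frac12\Sigma\cap S$. In particular, colours of type (a) are divisorial. Axioms (A) and (Σ2) are now part of admissibility. Axiom (Σ1) follows from admissibility and Lemma 5.1.

So (L) gives a complex space with the same $\Xi$, $\mathcal V$, $S^p$ and colours of type (a). The other colours are recovered from (K1) and (K2) in the same way over both fields. Hence the datum of $Y$ is a Luna datum.

### 7.3. Existence and integral models

Let $Y$ be a complex spherical homogeneous space. Apply Theorem 6.4(b) to $O(Y)$, obtaining $A$ over $R[t_\sigma]$ with $R=\mathbb Z[1/N]$. In the notation of §6.1, put
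$$\widetilde{\mathcal Y}=\mathcal U\cap\{t=1\},\qquad\mathcal Y=\widetilde{\mathcal Y}/T_\Delta.$$
The torus $T_\Delta$ acts as a subtorus of the grading torus. So the charts of §6.1 construct this quotient and show that it is quasi-projective.

The scheme $\mathcal Y$ is the $G$-saturation of an open subset $P_u\times T_\Xi$. Hence it is smooth, has an $R$-point, and has homogeneous geometric fibres. The orbit map is flat by the fibrewise criterion, so $\mathcal Y=G_R/\mathcal H$ with $\mathcal H$ flat and closed.

By Proposition 6.3, $\widetilde{\mathcal Y}_k$ has the lattice and valuation cone of $\widetilde Y$. We now determine its colours $D'$. Each $\rho_{D'}$ is a nonnegative integral combination of the $\rho_D$. It is nonzero because $\{s_\emptyset\neq0\}$ is the open Borel orbit. By (K1),
$$\sum_{D'}n_{D',\alpha}\rho_{D'}=\sum_Dn_{D,\alpha}\rho_D.\tag{5}$$

If the right side is $0$, then $\alpha$ moves no colour. If it is $\rho_D$, then $\alpha$ moves one colour, with degree 1 and valuation $\rho_D$.

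Otherwise $\alpha$ has type (a) or (2a) over $\mathbb C$. By (K2), it has one of these types over $k$, so $\sum_{D'}n_{D',\alpha}\ge2$. Now (5) forces equality, and forces each $\rho_{D'}$ that occurs to be some $\rho_D$. If the right side involves two different $D$, the type over $k$ is (a). If it is $2\rho_D$, then $p\ne2$, $2\alpha\in\widetilde\Xi$ and $\alpha\notin\widetilde\Xi$. The type is then (2a), by (K1).

Thus $\widetilde{\mathcal Y}_k$ is untwisted, and the rule $\rho_{D'}=\rho_D$ defines a surjection $D'\mapsto D$. For each $\alpha$, it is a degree-preserving bijection on the colours moved by $\alpha$. It is also injective overall:

- A colour $D$ of type (a) is divisorial. By Lemma 3.1, $\{s_{\{D\}}\neq0\}$ contains only one Borel-stable prime divisor.
- A colour of type (2a) is moved by only one root.
- For type (b), (K2) gives the same identifications over $k$ as over $\mathbb C$.

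Passing to the quotient by $T_\Delta$, we see that $\mathcal Y_k$ is untwisted with the datum of $Y$. By §7.2, $\mathcal Y_{\mathbb C}\cong Y$. This proves **Theorem B(1)** and completes **Theorem A**.

Suppose $Y$ has a wonderful compactification. Then the primitive spherical roots $\sigma/d_\sigma$ form a basis of $\Xi$. Substitute $t_\sigma=u_\sigma^{d_\sigma}$, with $\deg u_\sigma=\sigma/d_\sigma$, and form $\mathcal W$ as in §6.1. The complement of its boundary is
$$\widetilde{\mathcal Y}/\operatorname{Hom}(\widetilde\Xi/\Xi,\mathbb G_m)=\mathcal Y.$$
Each geometric fibre is a simple toroidal embedding whose cone is the whole valuation cone. So it is complete, and by §6.1 it is wonderful.

A flat projective closure of $\mathcal W$ has connected fibres, by Zariski's connectedness theorem. Each fibre of $\mathcal W$ is nonempty, open and closed in the corresponding fibre of the closure. Hence $\mathcal W$ is projective. This proves **Theorem B(2)**.

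Finally let $X$ be an affine embedding of $Y$. Let $X_k$ be the embedding of $\mathcal Y_k$ with the same coloured cone. It is affine, because the affineness criterion in [Kn1] depends only on the datum and the cone.

Over either field, a $G$-stable prime divisor has primitive $\rho_D$, by the statement about value groups in the proof of Proposition 6.3. So $O(X)$ and $O(X_k)$ have the same weight monoid and valuation cone. By Theorem 6.4 and Proposition 6.3, they are base changes of a single $R$-algebra $A(1)$. The spectrum of $A(1)^{T_\Delta}$ is the model required in **Theorem B(3)**. ∎

### 7.4. Proof of the Corollary

The condition on $H$ says that the orbit map $B\to Y$ at a general point $y$ is smooth. Then $P_\alpha\to Y$ is smooth, so the preimage of a colour $D$ is reduced. This preimage is a $B$-torsor over the fibre of $P_\alpha\times^BD\to Y$ at $y$. That fibre is therefore reduced, and $Y$ is untwisted.

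By §7.3, the open $B$-orbit of any untwisted $Y$ is $P_u\times T_\Xi$. Its orbit map is smooth exactly when $T\to T_\Xi$ is smooth, that is, when $X^*(T)/\Xi$ has no $p$-torsion. Now apply Theorem A. ∎

### 7.5. Proof of Theorem C

By Proposition 4.1, $O=O(X)$ has a good filtration. Up to a character twist, $H^0(X,\mathcal L)$ is a direct summand of $O$, so it has one too.

The Rees algebra satisfies $\widehat O/t=A_0$, which is strongly $F$-regular. Since $F$-rationality deforms [HH, Theorem 4.2], $\widehat O$ is $F$-rational along $t=0$. The non-$F$-rational locus is closed and stable under the contracting $\mathbb G_m$-action, so it is empty.

Thus $O[t^{\pm1}]$ is $F$-rational, and in particular Cohen–Macaulay. It is factorial, hence Gorenstein, hence strongly $F$-regular. So is its direct summand $O$.

If $X$ is projective, the section ring of an ample $B$-stable divisor is a direct summand of $O$. Therefore $X$ is globally $F$-regular, which gives the splitting and vanishing statements [Sm]. In general, Sumihiro's theorem covers $X$ by open subsets of projective embeddings of the same homogeneous space. So all its local rings are strongly $F$-regular. ∎

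## References

- [AB] V. Alexeev, M. Brion, *Moduli of affine schemes with reductive group action*, J. Algebraic Geom. 14 (2005).
- [ACF] R. Avdeev, S. Cupit-Foutou, *New and old results on spherical varieties via moduli theory*, Adv. Math. 328 (2018).
- [BCF] P. Bravi, S. Cupit-Foutou, *Equivariant deformations of the affine multicone over a flag variety*, Adv. Math. 217 (2008).
- [BI] M. Brion, S. P. Inamdar, *Frobenius splitting of spherical varieties*, Proc. Sympos. Pure Math. 56 (1994).
- [BP] P. Bravi, G. Pezzini, *Primitive wonderful varieties*, Math. Z. 282 (2016).
- [Br] M. Brion, *The total coordinate ring of a wonderful variety*, J. Algebra 313 (2007).
- [BS] H. Bao, J. Song, *Coordinate rings on symmetric spaces*, arXiv:2402.08258; *Dual canonical bases and embeddings of symmetric spaces*, arXiv:2505.01173.
- [BVS] P. Bravi, B. Van Steirteghem, *The moduli scheme of affine spherical varieties with a free weight monoid*, IMRN (2016).
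- [CF] S. Cupit-Foutou, *Wonderful varieties: a geometrical realization*, arXiv:0907.2852.
- [DS] C. De Concini, T. A. Springer, *Compactification of symmetric varieties*, Transform. Groups 4 (1999).
- [Gr] F. Grosshans, *Contractions of the actions of reductive algebraic groups in arbitrary characteristic*, Invent. Math. 107 (1992).
- [Ha] M. Hashimoto, *Surjectivity of multiplication and F-regularity of multigraded rings*, Contemp. Math. 331 (2003); *Good filtrations and F-purity of invariant subrings*, J. Math. Soc. Japan 63 (2011).
- [HH] M. Hochster, C. Huneke, *F-regularity, test elements, and smooth base change*, Trans. AMS 346 (1994).
- [HL] W. Haboush, N. Lauritzen, *Varieties of unseparated flags*, Contemp. Math. 153 (1993).
- [J] J. C. Jantzen, *Representations of Algebraic Groups*, 2nd ed., AMS, 2003.
- [Kn1] F. Knop, *The Luna–Vust theory of spherical embeddings*, Proc. Hyderabad Conference on Algebraic Groups, 1991.
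- [Kn2] F. Knop, *Localization of spherical varieties*, Algebra Number Theory 8 (2014).
- [Kn3] F. Knop, *Spherical roots of spherical varieties*, Ann. Inst. Fourier 64 (2014).
- [KR] F. Knop, G. Röhrle, *Spherical subgroups in simple algebraic groups*, Compos. Math. 151 (2015); *Spherical subgroups in reductive algebraic groups*, arXiv:2607.03864.
- [Lo] I. Losev, *Uniqueness property for spherical homogeneous spaces*, Duke Math. J. 147 (2009).
- [Lu] D. Luna, *Variétés sphériques de type A*, Publ. Math. IHÉS 94 (2001).
- [SGA2] A. Grothendieck, *Cohomologie locale des faisceaux cohérents et théorèmes de Lefschetz locaux et globaux*, 1968.
- [Sm] K. E. Smith, *Globally F-regular varieties*, Michigan Math. J. 48 (2000).
- [Sp] T. A. Springer, *The classification of involutions of simple algebraic groups*, J. Fac. Sci. Univ. Tokyo 34 (1987).
- [St] E. Strickland, *A vanishing theorem for group compactifications*, Math. Ann. 277 (1987).
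- [Ta] R. Tange, *Embeddings of spherical homogeneous spaces in characteristic p*, Math. Z. 288 (2018).
- [Wa] B. Wasserman, *Wonderful varieties of rank two*, Transform. Groups 1 (1996).
- [We] T. Wedhorn, *Spherical spaces*, Ann. Inst. Fourier 68 (2018).
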